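\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}
\title[Finite dependence and distributed algorithms]{Finitely dependent processes beyond constant-time distributed algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If a local constraint problem on $\Z^d$ is solved by a constant-time distributed algorithm, then it has a stationary finitely dependent solution. We show that the converse fails for every $d\geq 2$. In particular, we prove that $\Z^d$ has a stationary finitely dependent domino tiling if and only if $d\geq 3$. Our examples admit no finitary coding of finite expected coding volume. On the product of a regular tree and $\Z$ we construct an automorphism-invariant finitely dependent process that is not a factor of i.i.d.\ at all. Thus amenability cannot be dropped from Spinka's theorem that finitely dependent processes are finitary factors of i.i.d.
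\end{abstract}
\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and basic definitions}
There are two natural ways to say that a random solution of a constraint problem is local. One can ask that a local rule computes it, or only that its distant parts are independent. Holroyd and Liggett \cite{HL} discovered that the second notion is surprisingly rich: $\Z$ has a stationary proper $4$-colouring whose restrictions to any two non-adjacent sets are independent. Feeding such colourings to local rules gives finitely dependent solutions of many other problems. We study whether finite dependence can solve anything more, and show that it can. The table lists our examples.

\begin{table}[h!]
\begin{center}\small
\begin{tabular}{l|l|l}
\textbf{Problem}&\textbf{Finitely dependent}&\textbf{Ruled out}\\ \hline
Odd configurations, $\Z^2$& yes & constant-time algorithms\\ \hline
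Domino tilings, $\Z^d$, $d\geq3$& yes & constant-time algorithms\\ \hline
Odd configurations, tree $\times\,\Z$& yes & all factors of i.i.d.\\ \hline
\end{tabular}
\end{center}
\end{table}

\subsection{Finite dependence and distributed algorithms}
Our processes take finitely many values and are indexed by the vertices, edges or squares of a graph. On $\Z^d$ we use the $\ell^\infty$-distance, and \emph{stationary} means invariant under translations.

\begin{definition}
A process is {\bf finitely dependent} if, for some $k$, its restrictions to any two sets at distance greater than $k$ are independent.
\end{definition}

The next notion is due to Elek \cite{Elek}. We state it for $\Z^d$, where the algorithm may use the coordinate directions.

\begin{definition}
Let $s\geq1$ and let $Q$ be a finite set with $|Q|\geq(2s+1)^d$. A labeling $\Z^d\to Q$ is {\bf $s$-separating} if distinct vertices at distance at most $s$ have distinct labels. A {\bf constant-time distributed algorithm} is a translation-equivariant map from $s$-separating labelings to edge configurations, such that the output on an edge depends only on the labels within a fixed distance of it.
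\end{definition}

These algorithms solve the same local problems as continuous maps on free Cantor actions, and as $O(\log^*n)$-round algorithms in the $\mathcal{LOCAL}$ model \cite{Bern,GR}. Every problem they solve has a stationary finitely dependent solution. Indeed, finitely dependent separating labelings exist (Lemma \ref{labels}), and the number of labels can be reduced locally \cite{Elek}. This implication holds on all graphs of bounded degree \cite{Akbari}. The converse is the basic question in comparing the two notions; see \cite{GR,Akbari}. We answer it negatively on $\Z^d$ for every $d\geq2$ (Theorem \ref{separation}).

The planar example is very simple. Let $T$ be a tree, for instance $\Z$. The $4$-cycles of the product graph $T\times\Z$ are called squares.

\begin{definition}
A map $c:E(T\times\Z)\to\{\pm1\}$ is an {\bf odd configuration} if its product around every square is $-1$.
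\end{definition}

These are the fully frustrated couplings of Villain \cite{Villain}. For $T=\Z$ the uniform measure on them is dual to the uniform odd subgraph, a relative of the uniform even subgraph studied in \cite{ARS}.

\subsection{Factors of i.i.d.}
Let a group $\Gamma$ act on a graph. A process is a {\bf $\Gamma$-factor of i.i.d.}\ if it is a measurable $\Gamma$-equivariant function of independent uniform $[0,1]$-labels on the vertices. For a factor on the edges of $\Z^d$, the {\bf coding radius} $R$ is the least $n$ such that the labels in $[-n,n]^d$ almost surely determine the values on the edges $\{0,e_1\},\dots,\{0,e_d\}$. The factor is {\bf finitary} if $R<\infty$ almost surely. Its {\bf coding volume} is $(2R+1)^d$.

Spinka \cite{Spinka} proved that invariant finitely dependent processes on transitive amenable graphs are finitary factors of i.i.d. This leaves two questions.
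\begin{enumerate}
\item Can the coding always be chosen with finite expected volume? For certain finitely dependent colourings of $\Z$ even exponential tails are possible \cite{HHL}.
\item On a nonamenable graph, is an invariant finitely dependent process always a factor of i.i.d.? See Lyons \cite{Lyons} and Spinka \cite{Spinka}.
\end{enumerate}
The answer to the first is no on $\Z^d$ for every $d\geq2$ (Theorem \ref{separation}). The answer to the second is no on the product of a regular tree and $\Z$ (Theorem \ref{notfiid}). The proof of the latter adapts Popa's deformation and spectral gap argument \cite{Popa}. We do not settle the second question for the regular tree itself.

\subsection{Domino tilings}
A {\bf domino tiling} is a perfect matching of $\Z^d$. Gao, Jackson, Krohne and Seward \cite{GJKS} used tori of odd size to rule out continuous perfect matchings. In the plane, height functions rule out finitely dependent ones too. This method was developed for $3$-colourings in \cite{HSW} and for tilings by Chandgotia and Thorat \cite{CT}. It does not decide the domino problem in higher dimensions. We prove that a stationary finitely dependent domino tiling exists exactly when $d\geq3$ (Theorem \ref{domino}).

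The construction follows Elek's scheme \cite{Elek}: use a separating labeling to cut the graph into bounded pieces, then solve the problem exactly in each piece. For matchings this scheme only gives approximate solutions, since a piece may contain unequal numbers of even and odd vertices. We give the algorithm a second finitely dependent input, a three-dimensional version of the odd configuration. It tells the pieces how to exchange their surplus vertices.

\section{Odd configurations and odd periods}
In this section we construct the basic process and prove the lower bounds on $\Z^d$.

\subsection{The uniform odd configuration}
For $\sigma:V(T\times\Z)\to\{\pm1\}$, put $\delta\sigma(uv)=\sigma(u)\sigma(v)$.

\begin{proposition}\label{odd}
For every tree $T$ there is a random odd configuration on $T\times\Z$ that is invariant under all automorphisms and whose restrictions to vertex-disjoint sets of edges are independent.
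\end{proposition}
\begin{proof}
Let $c_0$ be $(-1)^n$ on the edges of $T\times\{n\}$ and $1$ on the other edges. It is odd. Put $c=c_0\cdot\delta\sigma$, where the values of $\sigma$ are independent fair signs. Then $c$ is odd and has the required independence.

Let $c_1$ be any odd configuration. The product of $c_0c_1$ around every square is $1$, so $c_0c_1=\delta\sigma_1$ for some $\sigma_1$. To find $\sigma_1$, define it first on the tree $T\times\{0\}$ and then along each line $\{v\}\times\Z$. Since $\sigma\sigma_1$ has the same law as $\sigma$, the law of $c$ does not change when $c_0$ is replaced by $c_1$. Automorphisms map odd configurations to odd configurations, so they preserve this law.
\end{proof}

The deterministic configuration $c_0$ is not invariant. It cannot affect independence, and the random signs make its lack of invariance invisible.

\subsection{The periodic obstruction}
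\begin{theorem}\label{separation}
Consider odd configurations if $d=2$, and domino tilings if $d\geq3$.
\begin{enumerate}
\item The problem has a stationary finitely dependent solution on $\Z^d$.
\item No constant-time distributed algorithm solves it.
\item Every finitary factor of i.i.d.\ that solves it satisfies
\[\P(R>n)\geq(2n+3)^{-d}\quad\text{for all }n\geq0.\]
In particular, its expected coding volume is infinite.
\end{enumerate}
\end{theorem}
\begin{proof}
Part (1) is Proposition \ref{odd} for $d=2$, and Theorem \ref{domino} below for $d\geq3$.

For odd $m\geq3$, no solution is invariant under $m\Z^d$. A periodic tiling would give a perfect matching of a torus with an odd number of vertices. For a periodic odd configuration, multiply the conditions over the $m^2$ squares of the torus. Each edge occurs twice, so we get $1=(-1)^{m^2}$.

For (2), take an odd $m>2s$. The greedy algorithm gives an $s$-separating $Q$-labeling of $(\Z/m\Z)^d$. On its lift to $\Z^d$, a distributed algorithm would output an $m\Z^d$-invariant solution.

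For (3), put $m=2n+3$. The event $\{R\leq n\}$ depends only on the labels in $[-n,n]^d$, and on this event the output at the origin is a function of these labels. Lift independent uniform labels from $(\Z/m\Z)^d$ to $\Z^d$, and apply this function at each vertex where the corresponding event holds. The labels in every ball of radius $n+1$ are independent. Each constraint involves only outputs at vertices within distance $1$ of one vertex. Hence almost surely every constraint whose outputs are all defined is satisfied.

If $m^d\,\P(R>n)<1$, then with positive probability all outputs are defined. This gives a periodic solution, which is impossible. Finally,
\[\E(2R+1)^d=1+\sum_{n\geq0}\big((2n+3)^d-(2n+1)^d\big)\P(R>n)=\infty.\qedhere\]
\end{proof}

\begin{remark}
Theorem \ref{separation} concerns infinite grids. It does not give a problem that separates the two notions and is solvable on every finite graph.
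\end{remark}

\section{A finitely dependent process that is not a factor of i.i.d.}
We now replace one factor of $\Z^2$ by a nonamenable tree. Fix $q\geq3$. Let $H$ be the free product of $q$ groups of order two, let $\Sigma$ be the set of their generators, and let $T$ be the Cayley graph of $H$. Thus $T$ is the $q$-regular tree, and $\Gamma=H\times\Z$ acts simply transitively on the vertices of $T\times\Z$.

\begin{theorem}\label{notfiid}
No $\Gamma$-factor of i.i.d.\ on $T\times\Z$ is almost surely an odd configuration. Consequently, the automorphism-invariant finitely dependent process of Proposition \ref{odd} is not a factor of i.i.d.
\end{theorem}
\begin{proof}
Let $\tau$ generate the factor $\Z$. If $f$ is a function of i.i.d.\ labels on $\Gamma$, write $f^\gamma(\omega)=f(\gamma^{-1}\omega)$. We use two standard facts.
\begin{itemize}
\item The shift $\tau$ is mixing. So $f^\tau=f$ forces $f$ to be constant, and $f^\tau=-f$ forces $f=0$.
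\item On square-integrable functions of mean zero, the operator $f\mapsto q^{-1}\sum_{s\in\Sigma}f^s$ has norm at most $2\sqrt{q-1}/q<19/20$. This is Kesten's bound, since the representation of $H$ on these functions embeds in a multiple of the regular representation; see \cite{LN}.
\end{itemize}

Suppose that an odd factor exists, defined on $\Omega=[0,1]^\Gamma$. Let $a$ be its value on the edge from the identity to $\tau$. Let $b_s$ be its value on the edge from the identity to $s\in\Sigma$. Oddness says that
\begin{equation}\label{square}
a\,a^s\,b_s\,b_s^\tau=-1\qquad(s\in\Sigma).
\end{equation}
Define a unitary operator on the complex space $L^2(\Omega)$ by $Uf=af^\tau$.

\begin{lemma}\label{noeigen}
The operator $U$ has no eigenvector.
\end{lemma}
\begin{proof}
Suppose that $af^\tau=\lambda f$ with $f\neq0$. Then $|\lambda|=1$ and $|f|$ is $\tau$-invariant, so we may assume $|f|=1$. Fix $s\in\Sigma$. Since $s$ commutes with $\tau$, we also have $a^s(f^s)^\tau=\lambda f^s$. By \eqref{square}, the function $F=b_sf\overline{f^s}$ satisfies
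\[F^\tau=b_s^\tau\,a\,a^s f\overline{f^s}=-F.\]
This is impossible, as $|F|=1$.
\end{proof}

\begin{lemma}\label{gap}
Let $\eta=1/200$. Let $\alpha$ and $\beta_s$, $s\in\Sigma$, be $\{\pm1\}$-valued functions of i.i.d.\ labels on $\Gamma$, each equal to $-1$ with probability at most $\eta$. Suppose that $\alpha\,\alpha^s\beta_s\,\beta_s^\tau=1$ for all $s\in\Sigma$. Then $\alpha=gg^\tau$ for some measurable $\{\pm1\}$-valued $g$.
\end{lemma}
\begin{proof}
Put $Y_n=\alpha\,\alpha^\tau\cdots\alpha^{\tau^{n-1}}$, with $Y_0=1$, and $m_n=\E Y_n$. Telescoping gives $Y_nY_n^s=\beta_s\beta_s^{\tau^n}$. So $\E[Y_nY_n^s]\geq1-4\eta$, and the norm bound yields
\[1-4\eta\leq m_n^2+\tfrac{19}{20}(1-m_n^2).\]
Hence $1-m_n^2\leq80\eta$, and $|m_n|>1/2$. Since $m_0=1$ and $|m_{n+1}-m_n|\leq2\eta$, we have $m_n>1/2$ for all $n$.

The operator $Vf=\alpha f^\tau$ is unitary and $V^n1=Y_n$. By the mean ergodic theorem, the averages of the $Y_n$ converge to a real function $g$ with $\alpha g^\tau=g$ and $\E g\geq1/2$. Then $|g|$ is a nonzero constant, and we divide by it.
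\end{proof}

Let $\omega,\omega',u$ be independent elements of $\Omega$. For $0\leq t\leq1$, put $\omega_t(v)=\omega'(v)$ if $u(v)\leq t$, and $\omega_t(v)=\omega(v)$ otherwise. Each $\omega_t$ is an i.i.d.\ labeling, with $\omega_0=\omega$ and $\omega_1=\omega'$ almost surely. For $0\leq j<m$, set
\[\alpha_j=a(\omega_{j/m})\,a(\omega_{(j+1)/m}),\qquad
\beta_{j,s}=b_s(\omega_{j/m})\,b_s(\omega_{(j+1)/m}).\]

The two labelings involved differ at a given vertex with probability at most $1/m$. The functions $a$ and $b_s$ can be approximated in probability by functions of finitely many labels. So, for large $m$, every $\alpha_j$ and $\beta_{j,s}$ equals $-1$ with probability at most $\eta$. Multiplying two copies of \eqref{square} gives $\alpha_j\alpha_j^s\beta_{j,s}\beta_{j,s}^\tau=1$.

Apply Lemma \ref{gap} to the i.i.d.\ labels $(\omega,\omega',u)$ for each $j$, and multiply the results. We obtain a $\{\pm1\}$-valued function $g(\omega,\omega',u)$ with
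\begin{equation}\label{cob}
a(\omega)\,a(\omega')\,g^\tau=g.
\end{equation}

Let $K:L^2(\Omega^2)\to L^2(\Omega)$ be the nonzero Hilbert--Schmidt operator
\[(Kh)(\omega)=\int g(\omega,\omega',u)\,h(\omega',u)\,d\omega'\,du,\]
and let $U'$ be the unitary operator $h\mapsto a(\omega')h^\tau$ on $L^2(\Omega^2)$. By \eqref{cob}, $UK=KU'$. Therefore $U$ commutes with the nonzero positive compact operator $KK^*$. It preserves a nonzero finite-dimensional eigenspace of $KK^*$, and so it has an eigenvector. This contradicts Lemma \ref{noeigen}.
\end{proof}

\begin{remark}
Record at each vertex the signs on its edges, indexed by the generators. This gives a finite-valued, invariant, finitely dependent process on the group $\Gamma$ that is not a factor of any Bernoulli shift.
\end{remark}

\section{Finitely dependent domino tilings}
This section is devoted to the following theorem.

\begin{theorem}\label{domino}
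A stationary finitely dependent domino tiling of $\Z^d$ exists if and only if $d\geq3$.
\end{theorem}

Independent tilings of parallel copies of $\Z^3$ give a tiling of $\Z^d$ for $d>3$. So only the cases $d\leq3$ need proof.

\subsection{Dimensions one and two}
A stationary finitely dependent process is mixing under every nonzero translation. The shift exchanges the two tilings of $\Z$, which settles $d=1$. For $d=2$ we include a short form of the known height function argument \cite{HSW,CT}.

Suppose that we have a stationary finitely dependent tiling of $\Z^2$. Let $\xi(v)$ indicate that $v$ is matched to $v+e_1$ or $v+e_2$. Stationarity gives $\E\xi(v)=1/2$. Put
\[N_t(n)=\sum_{j=0}^{n-1}\xi(t+j,-j).\]
Counting the dominoes between two consecutive diagonals gives
\[|N_t(n)+N_{t+1}(n)-n|\leq1,\]
so $|N_0(n)-N_{2t}(n)|\leq2t$. For a fixed large $t$, these last two variables are independent and identically distributed. Hence $\Var N_0(n)\leq2t^2$ for every $n$.

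Let $\theta$ be the translation by $(1,-1)$ and $f=\xi(0)-1/2$. The sums $N_0(n)-n/2$ are bounded in $L^2$. A weak limit point $g$ of their Ces\`aro averages satisfies $f=g-g\circ\theta$. Then $e^{2\pi ig}\circ\theta=-e^{2\pi ig}$, contradicting mixing.

\subsection{The two random inputs}
From now on $d=3$. The first input breaks symmetry.

\begin{lemma}[\cite{HL}]\label{labels}
For every $s$ there is a stationary finitely dependent $s$-separating labeling with finitely many labels.
\end{lemma}
\begin{proof}
We use the stationary $4$-colouring of $\Z$ described in the Introduction. For each nonzero vector $u$ of norm at most $s$, put a copy of it on each coset of $\Z u$, all copies being independent. Label a vertex by the list of its colours.
\end{proof}

The second input is a set of unit squares. For a set $S$ of squares, let $\partial S$ be the set of edges lying in an odd number of members of $S$. For a set $C$ of unit cubes, define the set of squares $\partial C$ in the same way. Then $\partial\partial C=\emptyset$. Let $E_1$ be the set of edges parallel to $e_1$.

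\begin{lemma}\label{squares}
There is a stationary finitely dependent set $S$ of squares with $\partial S=E_1$.
\end{lemma}
\begin{proof}
Let $S_0$ consist of the squares spanned by $e_1,e_2$ whose lowest corner has even second coordinate. Then $\partial S_0=E_1$. Let $C$ contain each unit cube independently with probability $1/2$, and put $S=S_0\triangle\partial C$. This set is finitely dependent and $\partial S=E_1$.

The set $S_0$ is invariant under translation by $e_1$ and by $e_3$. The set $S_0\triangle(S_0+e_2)$ consists of all squares spanned by $e_1,e_2$. It equals $\partial C_0$, where $C_0$ is the set of cubes whose lowest corner has even third coordinate. Since $C\triangle C_0$ has the same law as $C$, translation by $e_2$ also preserves the law of $S$.
\end{proof}

The set $C_0$ is where the third dimension is essential.

\subsection{A distributed partition into boxes}
A box is a product of three finite intervals of integers, and side lengths count vertices. Partitions like the following go back to Gao and Jackson \cite{GJ}.

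\begin{lemma}\label{boxes}
There is an absolute constant $J$ with the following property. For every $\ell\geq1$ there is $s$ such that, for any finite label set, a constant-time distributed algorithm turns an $s$-separating labeling into a partition of $\Z^3$ into boxes satisfying these conditions.
\begin{enumerate}
\item All side lengths lie between $\ell$ and $J\ell$.
\item If two boxes are joined by an edge, then all edges between them are parallel. Their endpoints in either box form a rectangle with both sides at least $\ell$.
\item Each box is within distance $1$ of at most $J$ boxes, itself included.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $r=24\cdot41^3\ell$ and $s=20r$, and order the labels. Go through the labels in order, adding a vertex to a set $N$ if no vertex added earlier is within distance $r$. The points of $N$ are more than $r$ apart, and every vertex is within distance $r$ of $N$.

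Go through the labels again. Each $z\in N$ chooses an integer $\rho_z\in[r,2r]$, and with it the six planes $x_i=z_i\pm(\rho_z+\frac12)$. It takes the least value for which these planes are at distance at least $\ell$ from all parallel planes already chosen by points within distance $20r$. There are at most $41^3$ such points, and each excludes fewer than $24\ell$ values. So a choice exists.

The cubes $Q_z=z+[-\rho_z,\rho_z]^3$ cover $\Z^3$. Assign each vertex to the centre of least label whose cube contains it. Cut $Q_z$ along the planes of all cubes meeting it. In each resulting box, either all vertices or none are assigned to $z$. Keep the boxes of the first kind. They partition $\Z^3$, and the whole procedure has bounded radius.

Consider two kept boxes that are equal or within distance $1$. The planes bounding them were chosen by points within distance $12r+1$ of one another. So two parallel planes among them either coincide or are at least $\ell$ apart. Also, side lengths are at most $4r+1$. This proves (1) and (2). Comparing volumes gives (3), because $r/\ell$ is an absolute constant.
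\end{proof}

\subsection{Tiling a box with a few holes}
Put $\eps(v)=(-1)^{v_1+v_2+v_3}$, and $\eps(A)=\sum_{v\in A}\eps(v)$ for finite $A$. We call $\eps(v)$ the sign of $v$.

\begin{lemma}\label{holes}
For every $K$ there is $L$ with the following property. Let $A$ be a box with all sides at least $L$. Let $D$ be a set of at most $K$ boundary vertices of $A$, at mutual distances at least $L$. If $\eps(D)=\eps(A)$, then $A\setminus D$ has a perfect matching.
\end{lemma}
\begin{proof}
Split each side of $A$ into intervals of length $2$. On a side of odd length, use one interval of length $3$, as near the middle as possible. This divides $A$ into blocks, which form a box-shaped grid $\Lambda$.

A block containing a vertex of $D$ is called a terminal and gets the sign of that vertex. If all sides of $A$ are odd, the unique $3\times3\times3$ block is also a terminal, with sign $-\eps(A)$. Since $\eps(D)=\eps(A)$, there are equally many positive and negative terminals, say $k\leq K$ of each. For large $L$, the sides of $\Lambda$ are at least $K$ and the terminals are more than $2K$ apart in $\Lambda$.

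We claim that $k$ disjoint paths in $\Lambda$ join the positive terminals to the negative ones. By Menger's theorem it suffices to show that no set $Z$ with $|Z|<k$ separates them. Some positive terminal and some negative terminal are at distance greater than $K$ from $Z$. They lie in cubes of side $k$ in $\Lambda$ that avoid $Z$.

After reflections, these cubes are $x+[0,k-1]^3$ and $x+u+[0,k-1]^3$, where $u$ has nonnegative coordinates. Let $\gamma$ be a monotone lattice path from $0$ to $u$. The paths
\[x+(j,k-1-j,0)+\gamma,\qquad 0\leq j<k,\]
lie in $\Lambda$ and join the two cubes. They are disjoint, since two points of $\gamma$ cannot differ by a nonzero multiple of $(1,-1,0)$. One of them avoids $Z$, which proves the claim.

Orient the $k$ paths from positive to negative terminals. For consecutive blocks $B,B'$ on a path, choose an edge from a negative vertex of $B$ to a positive vertex of $B'$. This is possible because the blocks share a face containing a $2\times2$ rectangle. Remove $D$ and the endpoints of the chosen edges.

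Each block with an even side has lost either nothing or two vertices of opposite signs. Such a block has a Hamiltonian cycle, so what remains of it has a perfect matching (Gomory's argument). The $3\times3\times3$ block, if present, has lost one vertex of its majority sign $\eps(A)$. A Hamiltonian path of this block breaks into two paths with even numbers of vertices, so it too can be matched. Adding the chosen edges completes the matching.
\end{proof}

\subsection{The algorithm}
Now we prove Theorem \ref{domino} for $d=3$. Put $K_0=J^4+1$, and let $L$ be given by Lemma \ref{holes} for $K=JK_0$. Choose $\ell>L$ so large that every rectangle with sides at least $\ell$ contains, for either sign, $K_0$ vertices of that sign which are at distance greater than $L$ from each other and from the complement of the rectangle in its plane.

Take a labeling from Lemma \ref{labels}, and compute from it the partition of Lemma \ref{boxes}. Independently, take the set $S$ of Lemma \ref{squares}. We first decide how many dominoes cross between neighbouring boxes. Rounding a flow between the pieces of a partition is a familiar step in Borel combinatorics; compare \cite{MU}.

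\medskip\noindent{\bf Step 1: an integer weighting.}
For a square $P$ spanned by $e_i,e_j$, with $i<j$, let $a_P$ be $1$ on its two edges parallel to $e_i$, $-1$ on its other two edges, and $0$ elsewhere. At every vertex, the values of $a_P$ on the incident edges add up to $0$. Hence
\[w=\tfrac12\mathbf 1_{E_1}+\tfrac12\sum_{P\in S}a_P\]
has sum $1$ at every vertex. Since $\partial S=E_1$, the function $w$ is integer-valued.

For a function $f$ on the edges and distinct boxes $A,B$, define the flux
\[\Phi_f(A,B)=\sum_{u\in A,\ v\in B,\ u\sim v}\eps(u)f(uv).\]
It is antisymmetric in $A,B$. If $f$ has sum $1$ at every vertex, then
\begin{equation}\label{balance}
\sum_{B\neq A}\Phi_f(A,B)=\eps(A),
\end{equation}
because each edge inside $A$ has endpoints of opposite signs.

\medskip\noindent{\bf Step 2: bounding the flux.}
Let $P$ have the vertices $v$, $v+e_i$, $v+e_i+e_j$, $v+e_j$, in this order. Its \emph{type} is the ordered quadruple of boxes containing them. Then $\Phi_{a_P}(A,B)$ is $\eps(v)$ times the number of steps from $A$ to $B$ in this cyclic sequence, minus $\eps(v)$ times the number of steps from $B$ to $A$. Thus squares of the same type have the same flux, up to sign.

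Each type is represented by finitely many squares. Let $S'$ contain the lexicographically first square of every type that occurs an odd number of times in $S$. Put
\[w'=\tfrac12\mathbf 1_{E_1}+\tfrac12\sum_{P\in S'}a_P,\qquad \Phi=\Phi_{w'}.\]
Again $w'$ has sum $1$ at every vertex, so $\Phi$ satisfies \eqref{balance}. Each type contributes to $\Phi_w-\Phi$ one half of an even multiple of an integer-valued flux. Therefore $\Phi$ is integer-valued.

The term $\frac12\mathbf 1_{E_1}$ contributes at most $1/2$ to $|\Phi(A,B)|$, since the signs in a rectangle add up to $0$ or $\pm1$. At most $J^4$ types involve $A$, and each contributes at most $1$. So
\[|\Phi(A,B)|\leq K_0,\]
a bound that does not depend on $\ell$.

\medskip\noindent{\bf Step 3: placing the dominoes.}
For each unordered pair of neighbouring boxes $A,B$, choose $|\Phi(A,B)|$ edges between them whose endpoints in $A$ have the sign of $\Phi(A,B)$. Require these endpoints to be at distance greater than $L$ from each other and from the complement of the rectangle in Lemma \ref{boxes}(2). Such a choice exists by the definition of $\ell$, and we take the lexicographically first one. By antisymmetry, the requirement is unchanged if $A$ and $B$ are exchanged.

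Let $D_A$ be the set of all endpoints in $A$ of chosen edges. It consists of at most $JK_0$ boundary vertices at mutual distances at least $L$. In particular, the chosen edges are disjoint. By \eqref{balance}, $\eps(D_A)=\eps(A)$. Lemma \ref{holes} gives a perfect matching of $A\setminus D_A$, and we take the lexicographically first one. Together with the chosen edges, these matchings form a domino tiling of $\Z^3$.

\medskip\noindent{\bf Step 4: stationarity and finite dependence.}
The function $\eps$ is not translation invariant, but a translation replaces it by $\eps$ or $-\eps$. Replacing $\eps$ by $-\eps$ also replaces $\Phi$ by $-\Phi$, so it changes none of our choices. The construction therefore commutes with all translations.

Whether an edge belongs to the tiling depends only on the labeling and on $S$ within a bounded distance of that edge. These two inputs are independent, stationary and finitely dependent. Hence the tiling is stationary and finitely dependent. This proves Theorem \ref{domino}, and completes the proof of Theorem \ref{separation}. \qed

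\end{document}
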